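\documentclass[11pt]{amsart}
\usepackage{amssymb}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\di}{\partial}
\newcommand{\dibar}{\overline{\partial}}
\newcommand{\bs}{\setminus}
\newcommand{\e}{\epsilon}

\numberwithin{equation}{section}

\begin{document}
\title[Intersection forms and hyperbolicity]
{Intersection forms and hyperbolicity of Stein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topology of a Stein surface can force it to be hyperbolic,
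even when it is simply connected. If the intersection form has three positive
directions, then the surface is of general type and measure hyperbolic, so it
is not dominable by $\C^2$ and not Oka. One positive direction already excludes
open subsets biholomorphic to $\C^2$. Nothing is assumed about the surface at
infinity. Thus a punctured K3 surface is homeomorphic to a Stein surface but
not to any Stein Oka surface, and the soft Oka principle of Forstneri\v c and
Slapar has no counterpart in which one changes the Stein structure of the
target. We also obtain a Picard theorem for transcendental curves: a closed
complex curve in $\C^2$ which cuts some ball in a smooth connected surface of
positive genus meets the image of every nondegenerate entire map.
\end{abstract}
\maketitle

\section{Introduction}
For an oriented four manifold $X$, compact or not, let
$b^+(X)\in\{0,1,\ldots,\infty\}$ be the supremum of the dimensions of those
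subspaces of $H_2(X;\R)$ on which the intersection form is positive definite.
A holomorphic map to a complex surface $X$ is {\em nondegenerate} if it has
rank two at some point, and $X$ is {\em dominable} if it receives a
nondegenerate map from $\C^2$. We write $\Delta$ for the unit disc in $\C$.
Our main results are Theorems \ref{T6.1} and \ref{T7.2}, and we begin with a
short form of the first.

\begin{theorem}
\label{Main1}
Let $X$ be a connected Stein surface.
\begin{itemize}
\item[(i)] If $b^+(X)\ge 1$, then no open subset of $X$ is biholomorphic to
$\C\times\Delta$. In particular, $X$ does not contain a copy of $\C^2$.
\item[(ii)] If $b^+(X)\ge 3$, then $X$ is measure hyperbolic and every
holomorphic map $\C\times\Delta\to X$ is degenerate. In particular, $X$ is
neither dominable nor an Oka manifold.
\end{itemize}
\end{theorem}

The hypotheses involve only the oriented topological manifold underlying $X$.
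The surface need not be algebraic or of finite topological type. Moreover, the
hypotheses can be verified on a relatively compact open subset. Hyperbolicity
usually passes from a manifold to its subdomains. Here a subdomain imposes it
on every Stein surface in which it lies.

The background is the Oka--Grauert theory; see \cite{F,GOka}. Every continuous
map from a Stein manifold to an Oka manifold is homotopic to a holomorphic map,
and Oka manifolds are dominable. For an arbitrary target, Forstneri\v c and
Slapar \cite{FS} proved a {\em soft Oka principle}: each homotopy class acquires
a holomorphic representative after a change of the Stein structure on the
source, which in dimension two may involve a change of the smooth structure.
Their theorem extends the existence theorems for Stein structures of Eliashberg
\cite{E} and Gompf \cite{Go}. The new structure is obtained by shrinking the
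source, and it depends on the homotopy class.

One would rather enlarge the target and make it Oka, since this would serve all
sources and all homotopy classes at once. Guo, Kusakabe and Wang \cite{GKW}
recently realized every countable finite dimensional homotopy type by an Oka
manifold, leaving open the problem of Stein realizations. Can the Stein
structures of Eliashberg and Gompf be chosen Oka? Riemann surfaces show that the
fundamental group may prevent this. We know of no earlier obstruction in the
simply connected case. Theorem \ref{Main1} provides one, and the Oka principle
then fails already for maps from the quadric
$Q=\{z\in\C^3\colon z_1^2+z_2^2+z_3^2=1\}$, which retracts onto the two-sphere.

\begin{corollary}
\label{Main2}
Let $Y$ be a simply connected Stein surface with $b^+(Y)\ge3$. Of the infinitely
many homotopy classes of maps $Q\to Y$, only the trivial one contains a
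holomorphic map. This remains so after any orientation preserving change of the
smooth and the Stein structure on $Y$.
\end{corollary}

There are many such $Y$. By Gompf's theorem \cite[Theorem 3.1]{Go}, the interior
of an oriented four dimensional handlebody with indices $\le2$ is orientation
preserving homeomorphic to a Stein surface. Hence every symmetric integer matrix
is the intersection matrix of a simply connected Stein surface. The next example
shows the role of the hypotheses in Theorem \ref{Main1}.

\begin{example}
\label{examples}
(a) {\em The Stein condition.} Let $M$ be a K3 surface with one point removed.
It is the interior of a handlebody with indices $0$ and $2$
\cite[\S 8.3]{GS}, so it is homeomorphic to a Stein surface. Since $b^+(M)$
equals $3$ or $19$ according to the orientation, every Stein surface
homeomorphic to $M$ is measure hyperbolic. Yet $M$ has a dominable complex
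structure. Indeed, the complement of a finite set in a two dimensional complex
torus is dominable \cite{BL}, and hence so is the complement of the sixteen
exceptional curves in a Kummer surface.

(b) {\em The sign.} If the polynomial $p$ has degree $k+1$ and simple zeros, then
$\{uv=p(z)\}\subset\C^3$ is a Stein Oka surface containing $\C^2$
\cite{F,KK}. It is homotopy equivalent to a wedge of $k$ two-spheres and has
negative definite intersection form. For $k=22$ it has the homotopy type of $M$.

(c) {\em The conclusion.} The surface $\{x^5+y^5+z^5=1\}\subset\C^3$ has $b^+=8$
and contains complex lines. So one cannot conclude Kobayashi hyperbolicity.

(d) {\em The dimension.} The fourfold $\{uv=x^d+y^d+z^d-1\}\subset\C^5$ has the
density property \cite{KK}, so it is Oka and contains $\C^4$. Up to sign, its
middle dimensional intersection form is that of the surface
$\{x^d+y^d+z^d=1\}$, whose positive and negative parts both grow without bound
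with $d$.
\end{example}

Theorem \ref{Main1} also has consequences for the value distribution of entire
maps. Following Rosay and Rudin \cite{RR}, call a set in $\C^2$
{\em unavoidable} if it meets the image of every nondegenerate holomorphic map
$\C^2\to\C^2$. No compact set is unavoidable, because of the Fatou--Bieberbach
maps. Algebraic curves with complement of logarithmic general type are
unavoidable \cite{CG,Sa}. Unavoidable discrete sets and transcendental curves
have been constructed by imposing infinitely many conditions near infinity
\cite{BF,RR}. It turns out that for a closed curve a single condition, on a
compact set, is enough.

\begin{theorem}
\label{Main3}
Let $C\subset\C^2$ be a closed complex curve. Assume that for some closed ball
$B$ the curve $C$ is smooth along $C\cap B$ and transverse to $\di B$, and that
$C\cap B$ is connected and of positive genus. Then $\C^2\bs C$ is measure
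hyperbolic and $C$ is unavoidable.
\end{theorem}

Outside $B$ the curve is arbitrary. The theorem should be compared with
Kusakabe's result \cite{Ku}, by which the complement of the compact piece
$C\cap B$ is an Oka manifold. In one variable, Picard's theorem says that the
zero set of an entire function is unavoidable as soon as it has two points, a
condition which is stable under perturbations. We obtain the same stability in
two variables.

\begin{corollary}
\label{Main4}
The space $\cO(\C^2)$, with the compact-open topology, contains a dense open set
of functions whose zero sets are unavoidable.
\end{corollary}

For affine algebraic surfaces Theorem \ref{Main1} follows from Hodge theory on a
projective compactification and the logarithmic version \cite{CG,Sa} of the
theorem that manifolds of general type are not dominable \cite{KO}. A general
Stein surface has no compactification, and we work instead with Sakai's
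integrable pluricanonical forms \cite{Sa}. The proof has three steps. First,
$L^2$ Hodge theory yields at least $b^+(X)/2$ independent square integrable
holomorphic two-forms. Next we show that on a Stein surface two independent
integrable forms already imply general type; this is false for compact
surfaces. Finally, integrability takes the place of compactness in a lower bound
for the K\"ahler--Einstein volume forms of an exhaustion.

We have not been able to decide whether a Stein surface with $b^+=1$ or $2$ can
be dominable; see Remark \ref{gap}.

\smallskip
{\em Organization of the paper.}
In \S 2 we fix notation and state the two analytic theorems on which we rely.
The three steps occupy \S 3, \S 4 and \S 5, with Lemma \ref{L3.1},
Theorem \ref{T4.3} and Proposition \ref{P5.2} as their conclusions.
Theorem \ref{Main1} and Corollary \ref{Main2} are proved in \S 6, and
Theorem \ref{Main3} and Corollary \ref{Main4} in \S 7.

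\section{Preliminaries}
Complex surfaces are assumed connected and carry the complex orientation. For
standard facts on Stein manifolds we refer to \cite{F,Ho}.

Poincar\'e duality identifies $H_2(X;\R)$ with the compactly supported de Rham
group $H^2_c(X;\R)$, and the intersection form with
$([\alpha],[\beta])\mapsto\int_X\alpha\wedge\beta$. If $U\subset X$ is open, then
$H_2(U;\R)\to H_2(X;\R)$ preserves intersection numbers. It is therefore
injective on positive definite subspaces, and
\begin{equation}
\label{monotone}
   b^+(U)\le b^+(X).
\end{equation}

We put $d^c=i(\dibar-\di)$, so $dd^c=2i\di\dibar$. In local holomorphic
coordinates $z$ let $dz=dz_1\wedge\cdots\wedge dz_n$ and
$d\lambda=\bigwedge_j i\,dz_j\wedge d\bar z_j$. A {\em volume form} is a
nonnegative form of top degree, locally $\mu=e^{v}d\lambda$; it may have zeros.
Where $\mu$ is smooth and positive, the closed $(1,1)$-form
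$\omega_\mu=dd^cv$ does not depend on the coordinates.

Let $K_X$ be the canonical bundle of $X$. A holomorphic section $\sigma$ of
$K_X^m$, locally $\sigma=s\,(dz)^m$, is called an {\em $m$-canonical form}. It
determines the volume form $|\sigma|^{2/m}=|s|^{2/m}d\lambda$. Expressions such
as $(\sum_i|\sigma_i|^2)^{1/m}$ are interpreted in the same way. We consider the
vector spaces
\[
   A_m(X)=\Bigl\{\sigma\in H^0(X,K_X^m)\colon \int_X|\sigma|^{2/m}<\infty\Bigr\},
   \qquad m\ge1.
\]
Their definition involves no metric. As in \cite{Sa}, a surface $X$ is
{\em of general type} if for some $m$ there are
$\sigma_0,\ldots,\sigma_N\in A_m(X)$ such that the meromorphic map
$[\sigma_0:\cdots:\sigma_N]$ to $\CP^N$ has rank two at some point.

Let $\B$ be the unit ball in $\C^2$. The {\em Kobayashi--Eisenman pseudovolume}
of a surface $X$ assigns to $\xi\in\Lambda^2T_xX$ the number
$e_X(\xi)=\inf|c|^2$. The infimum is over all $c\in\C$ and holomorphic maps
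$F\colon\B\to X$ with $F(0)=x$ and
$c\,dF_0(\di/\di z_1\wedge\di/\di z_2)=\xi$. We call $X$
{\em measure hyperbolic} if the set of points at which $e_X$ vanishes has
measure zero (see \cite[Chapter 7]{Ko}).

\begin{lemma}
\label{L2.1}
Measure hyperbolicity passes in both directions along unramified holomorphic
coverings. If $X$ is measure hyperbolic, then all holomorphic maps
$\C\times\Delta\to X$ and $\C^n\to X$ are degenerate.
\end{lemma}

\begin{proof}
Maps from $\B$ lift to coverings, so a covering map preserves the pseudovolume.
If $F\colon\C\times\Delta\to X$ has rank two at $(a,b)$, then the maps
$z\mapsto F(a+Rz_1,b+rz_2)$, with $r=1-|b|$ and $R\to\infty$, show that $e_X$
vanishes at $F(a,b)$. These points form a nonempty open set. A nondegenerate map
from $\C^n$ stays nondegenerate on a suitable affine plane.
\end{proof}

We need the extension theorem of Ohsawa and Takegoshi \cite{OT} in a form which
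allows an unbounded defining function.

\begin{theorem}
\label{OT}
There is an absolute constant $C_0$ with the following property. Let $W$ be a
Stein surface, let $f\in\cO(W)$ satisfy $df\ne0$ along $R=f^{-1}(0)$, and let $L$
be a holomorphic line bundle on $W$ with a smooth Hermitian metric $h$ of
semipositive curvature. For every $u\in H^0(R,K_R\otimes L)$ with
$\int_R|u|^2_h<\infty$ there is a $U\in H^0(W,K_W\otimes L)$ such that
$U=u\wedge df$ along $R$ and
\[
   \int_W\frac{|U|_h^2}{(1+|f|^2)^2}\le C_0\int_R|u|^2_h .
\]
\end{theorem}

This is \cite[Theorem 4.1]{De} with $q=0$ and $r=\alpha=1$. One takes for $s$ the
section $f$ of the trivial line bundle, normed by
$|s|^2=e^{-2}|f|^2/(1+|f|^2)$, and gives $L$ the metric $h(1+|f|^2)^{-2}$.

The second result is due to Cheng and Yau \cite[\S 4]{CY}; see also
\cite[\S 3]{vC}. Its hypothesis that the canonical bundle be positive always
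holds on a Stein manifold.

\begin{theorem}
\label{CY}
Let $\rho$ be a smooth strongly plurisubharmonic exhaustion function on a Stein
surface, let $c$ be a regular value, and let $W$ be a component of $\{\rho<c\}$.
Then $W$ has a complete K\"ahler--Einstein metric of negative Ricci curvature
which is uniformly equivalent to $-dd^c\log(c-\rho)$.
\end{theorem}

After scaling, the volume form $\Psi_W$ of this metric satisfies
\begin{equation}
\label{KE}
   \omega_{\Psi_W}>0,\qquad \omega_{\Psi_W}^2=\Psi_W .
\end{equation}
Since $-dd^c\log(c-\rho)\ge dd^c\rho/(c-\rho)$, we have $\mu/\Psi_W\to0$ at
$\di W$ for every volume form $\mu$ which is continuous on $\overline W$.

\section{Positive homology classes and holomorphic two-forms}
On a compact K\"ahler surface the Hodge index theorem gives
$b^+=2\dim A_1+1$, where the last term accounts for the K\"ahler class. On a
Stein surface this term disappears and an inequality remains. We represent
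compactly supported classes by $L^2$ harmonic forms, as in Anderson \cite{An},
and then use the Lefschetz decomposition, as in Gromov's $L^2$ Hodge theory
\cite{GKahler}.

\begin{lemma}
\label{L3.1}
Every Stein surface $X$ satisfies $b^+(X)\le2\dim_\C A_1(X)$.
\end{lemma}

\begin{proof}
Embed $X$ properly in some $\C^N$ and let $\theta$ be the K\"ahler form of the
induced metric. This metric is complete. It has infinite volume by Lelong's lower
bound for the volume of an analytic set in a ball.

Let $V$ be a finite dimensional space of real closed two-forms with compact
support such that $\int_X\beta\wedge\beta>0$ for all $0\ne\beta\in V$. It suffices
to find an injective $\R$-linear map $V\to A_1(X)$.

In the Hilbert space of real $L^2$ two-forms let $E$ be the closure of the set of
forms $da$, where $a$ is a smooth one-form with compact support. For $\beta\in V$
let $h$ be the orthogonal projection of $\beta$ to $E^\perp$. Then $h$ is weakly
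coclosed. It is also the $L^2$ limit of closed forms $\beta-da_j$, and hence is
weakly closed. By elliptic regularity $h$ is smooth, and $dh=d{*}h=0$. Write
$h^\pm=\frac12(h\pm{*}h)$. The wedge pairing is continuous in the $L^2$ norm, so
Stokes' theorem gives
\begin{equation}
\label{square}
   \|h^+\|^2-\|h^-\|^2=\int_Xh\wedge h
   =\lim_{j\to\infty}\int_X(\beta-da_j)^2=\int_X\beta\wedge\beta .
\end{equation}
Thus the linear map $\beta\mapsto h^+$ is injective on $V$.

On a K\"ahler surface a real self-dual form has a pointwise orthogonal
decomposition
\[
   h^+=u\,\theta+\sigma+\overline\sigma,
\]
where $u$ is a real function and $\sigma$ has type $(2,0)$. In our case $u$ and
$\sigma$ are square integrable. The $(2,1)$-part of the equation $dh^+=0$ reads
\begin{equation}
\label{type}
   \di u\wedge\theta+\dibar\sigma=0 .
\end{equation}
Applying $\dibar$ we get $\dibar\di u\wedge\theta=0$, so $u$ is harmonic. By
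completeness there are compactly supported functions $0\le\chi_j\le1$ which tend
to $1$ locally uniformly and satisfy $\sup|d\chi_j|\to0$. Integration by parts
gives
\[
   \int_X\chi_j^2|du|^2\le4\int_Xu^2|d\chi_j|^2\longrightarrow0 .
\]
Hence $u$ is constant, and $u=0$ because the volume is infinite. By (\ref{type})
the form $\sigma$ is holomorphic. So $\beta\mapsto\sigma$ is the required
injection.
\end{proof}

\section{Extending pluricanonical forms from a curve}
Two independent forms in $A_m(X)$ define a pencil of curves. We shall construct
many integrable forms on one curve of the pencil and extend them to $X$. The
extensions are only integrable against a weight, but the weight can be absorbed
by a power of one of the given forms.

The first lemma is a version of the $L^{2/m}$ extension theorem of Berndtsson and
P\u aun \cite{BP}. We repeat their argument to obtain the statement we need.

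\begin{lemma}
\label{L4.1}
Let $\Omega$ be a Stein surface and let $f\in\cO(\Omega)$ satisfy $df\ne0$ along
the possibly disconnected curve $R=f^{-1}(0)$. For every $k\ge2$ and
$q\in A_k(R)$ there is a $k$-canonical form $\eta$ on $\Omega$ such that
$\eta=q\,(df)^k$ along $R$ and
\begin{equation}
\label{weighted}
   \int_\Omega\frac{|\eta|^{2/k}}{(1+|f|^2)^2}<\infty .
\end{equation}
\end{lemma}

Here $\eta=q\,(df)^k$ means that, in local coordinates $(z,f)$, we have
$\eta=g(z,f)(dz\wedge df)^k$ and $q=g(z,0)(dz)^k$.

\begin{proof}
Put $w=(1+|f|^2)^{-2}$ and $I=\int_R|q|^{2/k}$. Let $W\Subset\Omega$ be a Stein
domain. Denote by $A$ the infimum of $a(\eta)=\int_W|\eta|^{2/k}w$ over all
$k$-canonical forms $\eta$ on $W$ which equal $q\,(df)^k$ along $R\cap W$.
Cartan's Theorem B gives an extension to all of $\Omega$, so $A<\infty$. We claim
that $A\le C_0I$.

Choose $k$-canonical forms $\tau_1,\ldots,\tau_l$ on $\Omega$ without common zeros
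on $\overline W$. For an extension $\eta$ with $a(\eta)<\infty$ and for $\e>0$
consider the smooth positive volume form
\[
   \nu=\Bigl(|\eta|^2+\e^k\sum_i|\tau_i|^2\Bigr)^{1/k}
   \le|\eta|^{2/k}+\e\sum_i|\tau_i|^{2/k}.
\]
Since $\omega_\nu\ge0$, the metric $h=\nu^{1-k}$ on $L=K_W^{k-1}$ has semipositive
curvature. The section $u=q\,(df)^{k-1}$ of $K_R\otimes L$ satisfies
$|u|_h^2\le|q|^{2/k}$. Theorem \ref{OT} yields another extension $U$ with
$\int_W|U|^2\nu^{1-k}w\le C_0I$. By H\"older's inequality,
\[
   A\le a(U)\le\Bigl(\int_W|U|^2\nu^{1-k}w\Bigr)^{1/k}
   \Bigl(\int_W\nu w\Bigr)^{1-1/k}
   \le(C_0I)^{1/k}\bigl(a(\eta)+c\,\e\bigr)^{1-1/k},
\]
where $c$ does not depend on $\eta$ or $\e$. Letting $\e\to0$ and $a(\eta)\to A$
proves the claim.

Now exhaust $\Omega$ by Stein domains $W_j$ and choose extensions $\eta_j$ on
$W_j$ with $\int_{W_j}|\eta_j|^{2/k}w\le C_0I+1$. The local densities of
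$|\eta_j|^{2/k}$ are plurisubharmonic, so the sequence is locally bounded by the
mean value inequality. A subsequence converges locally uniformly, and its limit
satisfies (\ref{weighted}) by Fatou's lemma.
\end{proof}

\begin{lemma}
\label{L4.2}
Let $R$ be a connected open Riemann surface with $A_m(R)\ne0$ for some $m$. Then
$\dim A_k(R)\ge2$ for all sufficiently large $k$.
\end{lemma}

\begin{proof}
If $g(z)(dz/z)^m$ is a nonzero $m$-canonical form on $\C^*$, then
$\int_0^{2\pi}|g(e^{s+it})|^{2/m}dt$ is a positive convex function of $s\in\R$, so
it is not integrable. Hence $R$ is neither $\C^*$ nor $\C$. Being open, $R$ is a
quotient $\Delta/\Gamma$ by a group acting freely and properly discontinuously.

The series $\sum_{\gamma\in\Gamma}|\gamma'|^2$ converges locally uniformly on
$\Delta$. For $k\ge2$ and $i=0,1$ consider the Poincar\'e series
\[
   q_i=\sum_{\gamma\in\Gamma}\gamma(z)^i\,\gamma'(z)^k\,(dz)^k .
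\]
These are $k$-canonical forms on $R$. As $t\mapsto t^{2/k}$ is subadditive,
integration over a fundamental domain $D$ gives
\[
   \int_R|q_i|^{2/k}\le\sum_{\gamma\in\Gamma}\int_D|\gamma'|^2d\lambda
   =\int_\Delta d\lambda<\infty .
\]
There is a $\delta\in(0,1)$ such that $a=\gamma^{-1}(0)$ satisfies
$|a|\ge\delta$ for every $\gamma\ne1$. If $r>0$ is small, then for these $\gamma$
and for $|z|\le r$ we have
\[
   |\gamma'(z)|=\frac{1-|a|^2}{|1-\bar az|^2}\le\frac{1-\delta^2}{(1-r)^2}<1 .
\]
Therefore the coefficient of $q_i$ tends to $z^i$ uniformly on $\{|z|\le r\}$ as
$k\to\infty$. So $q_0$ and $q_1$ are linearly independent for large $k$.
\end{proof}

\begin{theorem}
\label{T4.3}
A Stein surface $X$ with $\dim A_m(X)\ge2$ for some $m$ is of general type.
\end{theorem}

\begin{proof}
Let $\sigma_0,\sigma_1\in A_m(X)$ be linearly independent and let $Z$ be the zero
set of $\sigma_0$. Then $\Omega=X\bs Z$ is Stein, and $f=\sigma_1/\sigma_0$ is a
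nonconstant holomorphic function on $\Omega$. By the theorems of Sard and Fubini,
almost every $t$ in the open set $f(\Omega)$ is a regular value for which
\[
   \int_{f^{-1}(t)}\bigl|\sigma_0/(df)^m\bigr|^{2/m}<\infty .
\]
Replacing $\sigma_1$ by $\sigma_1-t\sigma_0$, we may assume that $t=0$ is such a
value. Let $R'$ be a component of $R=f^{-1}(0)$. It is noncompact because $X$ is
Stein, and $A_m(R')\ne0$. By Lemma \ref{L4.2} there are a multiple $k\ge2$ of $m$
and linearly independent forms $q_0,q_1\in A_k(R')$. Extend them by zero to the
other components of $R$. Lemma \ref{L4.1} gives $k$-canonical forms
$\eta_0,\eta_1$ on $\Omega$, equal to $q_i\,(df)^k$ along $R$, such that the
volume forms
\[
   \nu_i=|\eta_i|^{2/k}(1+|f|^2)^{-2}
\]
are integrable. Put
\[
   M=k+3km,\qquad \tau_i=\eta_i\,\sigma_0^{3k}\in H^0(\Omega,K_\Omega^M).
\]
We claim that $\tau_i$ extends to an element of $A_M(X)$.

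In coordinates near a point of $Z$, let $s_0,s_1$ and $g$ be the coefficients of
$\sigma_0,\sigma_1$ and $\eta_i$. Locally
\[
   (1+|f|^2)^{-2}=\frac{|s_0|^4}{(|s_0|^2+|s_1|^2)^2}\ge c\,|s_0|^4
\]
with $c>0$. Hence $|G|^{2/k}$ is locally integrable across $Z$, where
$G=g\,s_0^{2k}$. Near a smooth point of the reduced curve $Z$ choose the
coordinates so that $Z=\{z_1=0\}$. The mean value inequality on the bidisc
centered at $z$, with radii $|z_1|$ and a fixed small number, gives
$|G(z)|^{2/k}\le C|z_1|^{-2}$. Since $z_1$ divides $s_0$, the coefficient
$G s_0^k$ of $\tau_i$ is bounded. It extends holomorphically across the smooth
points of $Z$ by Riemann's theorem, and across the remaining discrete set by
Hartogs' theorem.

The volume form $\mu=(|\sigma_0|^2+|\sigma_1|^2)^{1/m}$ is integrable, and
$|\sigma_0|^2=\mu^m/(1+|f|^2)$. Thus
\[
   |\tau_i|^2=\nu_i^k\,\mu^{3km}\,(1+|f|^2)^{-k},\qquad
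   |\tau_i|^{2/M}\le\nu_i^{k/M}\mu^{1-k/M}\le\nu_i+\mu .
\]
This proves the claim.

With $l=M/m$, the forms $\sigma_0^l$ and $\sigma_0^{l-1}\sigma_1$ also belong to
$A_M(X)$. Among the quotients of our four forms are $f$ and
$\tau_1/\tau_0=\eta_1/\eta_0$. The first vanishes on $R'$ and has nonzero
differential there. The second restricts to the nonconstant meromorphic function
$q_1/q_0$ on $R'$. Their differentials are therefore independent at a generic
point of $R'$, and at such a point the map
$[\sigma_0^l:\sigma_0^{l-1}\sigma_1:\tau_0:\tau_1]$ has rank two.
\end{proof}

\section{A lower bound for the K\"ahler--Einstein volume}
On a compact surface of general type, pluricanonical forms give a volume form
$\mu$ with $\omega_\mu^2\ge c\mu$ for some $c>0$, and the Ahlfors lemma applies to
it. On an open surface we have no such pointwise estimate. We shall instead
compare $\mu$ with the K\"ahler--Einstein volume forms of an exhaustion, whose
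decreasing limit goes back to Cheng and Yau \cite{CY} and Mok and Yau \cite{MY}.
The comparison is an instance of the principle of Bedford and Taylor \cite{BT},
and it uses only the total mass of $\mu$.

Let $X$ be a Stein surface. Choose an exhaustion $W_1\Subset W_2\Subset\cdots$ by
domains as in Theorem \ref{CY}, and put $\Psi_j=\Psi_{W_j}$ and
$\omega_j=\omega_{\Psi_j}$. The following facts are standard.

\begin{lemma}
\label{L5.1}
The forms $\Psi_j$ decrease to a volume form $\Psi_X$. Either $\Psi_X$ vanishes
identically, or its zero set is locally pluripolar. The pseudovolume $e_X$ is
positive at every point where $\Psi_X$ is positive.
\end{lemma}

\begin{proof}
Let $W$ be a domain as in Theorem \ref{CY} and let $F$ be a holomorphic map from a
neighborhood of $\overline W$ to $W_j$. We claim that $\Theta=F^*\Psi_j$ satisfies
$\Theta\le\Psi_W$. The quotient $\Theta/\Psi_W$ tends to zero at $\di W$, so it has
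a positive maximum unless $\Theta\equiv0$. Near a maximum point $F$ is locally
biholomorphic, and at this point $0<\omega_\Theta\le\omega_{\Psi_W}$. By (\ref{KE})
we get $\Theta=\omega_\Theta^2\le\omega_{\Psi_W}^2=\Psi_W$ there, which proves the
claim.

Taking for $F$ an inclusion we see that $\Psi_{j+1}\le\Psi_j$ on $W_j$. Locally
$\Psi_j=e^{v_j}d\lambda$, where the functions $v_j$ are plurisubharmonic and
decrease. Their limit is plurisubharmonic or identically $-\infty$, and the
alternative follows because $X$ is connected.

Finally let $F\colon\B\to X$ be holomorphic. For $r<1$ the map $z\mapsto F(rz)$
takes a neighborhood of $\overline\B$ into some $W_j$. Applying the claim with
$W=\B$ and letting $r\to1$ we get $(F^*\Psi_X)(0)\le\Psi_\B(0)$. Hence $e_X$ is
bounded below by a fixed positive multiple of $\Psi_X$.
\end{proof}

\begin{proposition}
\label{P5.2}
If the Stein surface $X$ is of general type, then $\Psi_X\not\equiv0$.
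\end{proposition}

\begin{proof}
Choose $\sigma_0,\ldots,\sigma_N\in A_m(X)$ defining a map $\Phi$ of generic rank
two, and let $Z$ be their common zero set. The volume form
$\mu=(\sum_i|\sigma_i|^2)^{1/m}$ is continuous and integrable on $X$. On $X\bs Z$
the form $\gamma=\omega_\mu$ is a positive multiple of the pullback by $\Phi$ of
the Fubini--Study form. So $\gamma\ge0$ and $\int_{X\bs Z}\gamma^2>0$.

Fix $a>0$. The function $u_j=\log(a\mu/\Psi_j)$ is smooth on $W_j\bs Z$ and
satisfies $dd^cu_j=\gamma-\omega_j$. It tends to $-\infty$ at $Z$ and at $\di W_j$,
so $\{u_j\ge0\}$ is a compact subset of $W_j\bs Z$. Let $\chi\colon\R\to[0,1]$ be
smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on
$[1,\infty)$. By Stokes' theorem,
\begin{align*}
   \int\chi(u_j)\,(\gamma^2-\omega_j^2)
   &=\int\chi(u_j)\,dd^cu_j\wedge(\gamma+\omega_j)\\
   &=-\int\chi'(u_j)\,du_j\wedge d^cu_j\wedge(\gamma+\omega_j)\le0 .
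\end{align*}
On the set $\{u_j>0\}$ we have $\omega_j^2=\Psi_j<a\mu$. Therefore
\begin{equation}
\label{mass}
   \int_{\{u_j\ge1\}}\gamma^2\le\int_{\{u_j>0\}}\Psi_j\le a\int_X\mu .
\end{equation}
If $\Psi_X\equiv0$, the sets $\{u_j\ge1\}$ increase to $X\bs Z$, and (\ref{mass})
gives $\int_{X\bs Z}\gamma^2\le a\int_X\mu$. This is false for small $a$.
\end{proof}

\section{Stein surfaces with $b^+>0$}
We can now give the precise form of Theorem \ref{Main1}.

\begin{theorem}
\label{T6.1}
Let $X$ be a Stein surface.
\begin{itemize}
\item[(i)] If $b^+(X)\ge1$, then $X$ carries a nonzero square integrable
holomorphic two-form, and there is no injective holomorphic map
$\C\times\Delta\to X$.
\item[(ii)] If $b^+(X)\ge3$, then $X$ is of general type and $e_X$ is positive
outside a locally pluripolar set.
\item[(iii)] If $X$ or one of its connected unramified coverings has $b^+\ge3$,
then $X$ is measure hyperbolic, and all holomorphic maps $\C\times\Delta\to X$ and
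$\C^n\to X$ are degenerate.
\end{itemize}
\end{theorem}

\begin{proof}
In case (i), Lemma \ref{L3.1} gives a form $0\ne\sigma\in A_1(X)$. An injective
holomorphic map $F\colon\C\times\Delta\to X$ is biholomorphic onto an open set, so
$F^*\sigma=g\,dz_1\wedge dz_2$ with $g\in L^2(\C\times\Delta)$. For almost every
$z_2$ the entire function $g(\cdot,z_2)$ is square integrable and hence zero. Thus
$\sigma$ vanishes on an open set, a contradiction.

In case (ii), Lemma \ref{L3.1} gives $\dim A_1(X)\ge2$. By Theorem \ref{T4.3} the
surface is of general type, and Proposition \ref{P5.2} together with
Lemma \ref{L5.1} gives the assertion on $e_X$.

Part (iii) follows from (ii) and Lemma \ref{L2.1}, since coverings of Stein
manifolds are Stein and pluripolar sets have measure zero.
\end{proof}

Oka manifolds are dominable, so this proves Theorem \ref{Main1}.

\smallskip
{\em Proof of Corollary \ref{Main2}.}
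Let $f\colon Q\to Y$ be holomorphic. The group $SO_3(\C)$ acts transitively on
$Q$. For each $x\in Q$ its exponential map thus gives a holomorphic map
$\C^3\to Q$ which sends $0$ to $x$ and is submersive at $0$. By
Theorem \ref{T6.1} (iii) it follows that $f$ has rank at most one at $x$. Hence
$f$ pulls back every holomorphic two-form to zero.

On a Stein manifold each class in $H^2(Y;\C)$ is represented by a closed
holomorphic two-form \cite[\S 5.2]{Ho}. So $f_*[S^2]$ vanishes in $H_2(Y;\C)$.
The group $H_2(Y;\Z)$ is free, since $Y$ has the homotopy type of a two
dimensional complex, and it equals $\pi_2(Y)=[Q,Y]$ by the Hurewicz theorem.
Therefore $f$ is null-homotopic. This group is infinite because $b^+(Y)>0$. The
last assertion holds since $b^+$ is invariant under orientation preserving
homeomorphisms.
\qed

\smallskip
We record some further consequences. Part (a) below is a transcendental analogue
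of Comessatti's theorem that an orientable component of a real rational surface
is a sphere or a torus.

\begin{corollary}
\label{C6.2}
Let $X$ be a Stein surface.
\begin{itemize}
\item[(a)] If $X$ contains a copy of $\C^2$, in particular if $X$ has the density
property, then its intersection form is negative semidefinite. Every closed
connected orientable totally real surface in $X$ is then a sphere or a torus.
\item[(b)] If $X$ contains three pairwise disjoint closed orientable totally real
surfaces of genus at least two, then $X$ is measure hyperbolic.
\item[(c)] If $b^+(X)\ge3$, then every $\C$-complete holomorphic vector field on
$X$ is zero.
\end{itemize}
\end{corollary}

\begin{proof}
A Stein surface with the density property contains $\C^2$ by a theorem of Varolin
\cite{Va}. For a closed oriented totally real surface $S\subset X$ of genus $g$,
the complex structure identifies the tangent bundle with the normal bundle and
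reverses the orientation, so $[S]^2=2g-2$. Now (a) and (b) follow from
Theorem \ref{T6.1}. For (c), the flow of a nonzero complete field, applied to a
small transverse disc, is a nondegenerate map $\C\times\Delta\to X$.
\end{proof}

\begin{remark}
\label{gap}
Suppose that $b^+(X)$ equals $1$ or $2$, and let $0\ne\sigma\in A_1(X)$. By
Theorem \ref{T4.3}, either $X$ is of general type or $A_m(X)=\C\,\sigma^m$ for all
$m$. The second case is excluded if some nonconstant $f\in\cO(X)$ satisfies
$\int_X|f|^\e|\sigma|^2<\infty$ for an $\e>0$, since then $f\sigma^m\in A_m(X)$ for
large $m$. On an affine algebraic surface every regular function has this
integrability, but our argument does not produce such a function in general. For
example, no Stein surface which is orientation preserving homeomorphic to
$\CP^2\bs\{p\}$ contains $\C^2$, but we do not know whether one of them can be Oka.
\end{remark}

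\section{Complements of curves in $\C^2$}
The intersection form of a domain in $\C^2$ is zero, but this need not be so for
its coverings. We find positive classes in cyclic coverings by a standard
computation with the Levine--Tristram signature. Here is what we use; see
\cite[Proposition 2.4 and Theorem 3.1]{Co}.

Let $B$ be a closed oriented smooth four-ball, and let $S\subset B$ be a smooth,
compact, connected, oriented, properly embedded surface with nonempty boundary
$L\subset\di B$. Let $N$ be the $d$-fold cyclic covering of $B$ branched along
$S$, with $d$ prime. We identify $S$ with its preimage in $N$. For a $d$-th root
of unity $\zeta\ne1$, a subscript $\zeta$ denotes the $\zeta$-eigenspace of the
generating deck transformation in homology with complex coefficients. These
eigenspaces in $H_2(N;\C)$ are mutually orthogonal for the Hermitian extension of
the intersection form. Let $V$ be a Seifert matrix of a connected Seifert surface
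of $L$, and let $s(\zeta)$ and $n(\zeta)$ be the signature and the nullity of the
Hermitian matrix
\[
   H(\zeta)=(1-\zeta)V+(1-\bar\zeta)V^{T}.
\]
By Viro's theorem \cite{Vi}, the intersection form on $H_2(N)_\zeta$ has signature
$\pm s(\zeta)$, the sign depending on conventions. Moreover,
$\dim H_1(\di N)_\zeta=n(\zeta)=n(\bar\zeta)$.

\begin{lemma}
\label{L7.1}
If $S$ has genus $g$, then $b^+(\mathrm{Int}\,N\bs S)\ge4g$ for all sufficiently
large primes $d$.
\end{lemma}

\begin{proof}
Let $r$ be the number of components of $L$ and let $h$ be the genus of the Seifert
surface. The matrix $V$ has size $2h+r-1$, and the real skew-symmetric matrix
$V-V^T$ has rank $2h$. Hence
\[
   \lim_{t\to0}t^{-1}H(e^{it})=-i(V-V^T)
\]
has $h$ positive and $h$ negative eigenvalues. For $\zeta\ne1$ on the unit circle
and close to $1$, the matrix $H(\zeta)$ therefore has at least $h$ eigenvalues of
each sign, and so
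\begin{equation}
\label{signature}
   |s(\zeta)|+n(\zeta)\le r-1 .
\end{equation}
If $d$ is large, this holds for the four numbers $\zeta=e^{2\pi ij/d}$ with
$j=\pm1,\pm2$. Fix one of them.

Triangulate the pair $(B,S)$ and lift the triangulation to $N$. Each simplex not
in $S$ contributes one dimension to the $\zeta$-eigenspace of the chain complex,
and the simplices in $S$ contribute none. Since $H_0(N)_\zeta=H_4(N)_\zeta=0$, we
obtain
\[
   \dim H_2(N)_\zeta\ge\chi(B)-\chi(S)=2g+r-1 .
\]
The radical of the form on $H_2(N)_\zeta$ is the image of $H_2(\di N)_\zeta$. By
Poincar\'e duality on $\di N$ it has dimension at most $n(\zeta)$. In view of
(\ref{signature}), the number of positive eigenvalues of the form on
$H_2(N)_\zeta$ is at least
\[
   \tfrac12\bigl(2g+r-1-n(\zeta)-|s(\zeta)|\bigr)\ge g .
\]

The deck group acts trivially on $H_2(N,N\bs S;\C)\cong H_0(S;\C)$. Hence
$H_2(N)_\zeta$ lies in the image of $H_2(N\bs S;\C)$. Summing over the four values
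of $\zeta$ and lifting, we get a positive definite subspace of
$H_2(N\bs S;\C)$ of complex dimension $4g$. A real symmetric form and its
Hermitian extension have the same number of positive eigenvalues, and the lemma
follows.
\end{proof}

The next theorem contains Theorem \ref{Main3}. The curve may be singular or
reducible away from the ball, and the ball need not be pseudoconvex.

\begin{theorem}
\label{T7.2}
Let $C\subset\C^2$ be a closed analytic set of pure dimension one, and let
$B\subset\C^2$ be a smoothly embedded closed four-ball. Assume that $C$ is smooth
along $S=C\cap B$ and transverse to $\di B$, and that $S$ is connected and of
positive genus. Then $\C^2\bs C$ has a finite unramified covering of general type
and is measure hyperbolic. The image of every nondegenerate holomorphic map
$\C\times\Delta\to\C^2$ meets $C$.
\end{theorem}

\begin{proof}
The surface $S$ has nonempty boundary since $\C^2$ contains no compact curves.
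Let $d$ be a prime as in Lemma \ref{L7.1}, and let $P$ be an entire function whose
divisor is the reduced curve $C$. Put
\[
   Y=\{(z,w)\in\C^2\times\C^*\colon w^d=P(z)\}.
\]
This is a closed submanifold of $\C^2\times\C^*$, hence Stein, and it is a
$d$-sheeted unramified covering of $\C^2\bs C$. A meridian of $S$ permutes the
sheets cyclically, so $Y$ is connected. The meridian generates
$H_1(B\bs S;\Z)$, so the part of $Y$ over the interior of $B$ is
$\mathrm{Int}\,N\bs S$. By Lemma \ref{L7.1} and (\ref{monotone}) we have
$b^+(Y)\ge4$. The conclusions follow from Theorem \ref{T6.1} (ii) and
Lemma \ref{L2.1}.
\end{proof}

{\em Proof of Corollary \ref{Main4}.}
Let $\mathcal U$ be the set of all $P\in\cO(\C^2)$ for which there is a closed
round ball $B$ such that $dP\ne0$ on $S=P^{-1}(0)\cap B$, the curve $P^{-1}(0)$ is
transverse to $\di B$, and $S$ is connected and of positive genus. The zero set of
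every $P\in\mathcal U$ is unavoidable by Theorem \ref{T7.2}.

These conditions persist under perturbations of $P$ which are small in the $C^1$
norm on $B$. By the Cauchy estimates $\mathcal U$ is open. Every entire function is
a limit of polynomials of degree $k\ge3$ defining smooth projective curves
transverse to the line at infinity. The affine part of such a curve cuts every
sufficiently large ball about the origin in a connected surface of genus
$(k-1)(k-2)/2\ge1$. Hence $\mathcal U$ is dense.
\qed

\begin{remark}
The ball in Theorem \ref{T7.2} may be arbitrarily small. Suppose that an entire
function $P$ on $\C^2$ has an isolated critical point, with critical value $0$,
which is not a Morse point. Its Milnor fiber is connected and has positive genus
\cite[\S 10]{Mi}. So the level curves $\{P=t\}$ are unavoidable for all small
$t\ne0$. For instance, this holds for every entire function whose Taylor
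polynomial of degree three at the origin is $y^2-x^3$.
\end{remark}

\end{document}
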